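\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}

\begin{document}
\title{Slices of self-similar sets with arbitrary rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest intersection of a self-similar set $K\subseteq\R^d$ with an affine subspace of given dimension. The orthogonal parts of the defining maps need not commute, and the pieces of $K$ may overlap. We show that a slice can exceed the bound predicted by Marstrand's theorem and the similarity dimension only if exponentially many compositions of the maps agree on some affine subspace up to a super-exponentially small error. For algebraic parameters we deduce a formula, in every dimension and codimension, in terms of exact coincidences. In $\R^3$, under the open set condition, the formula says that the only obstructions are subsystems that preserve a line or a plane. If the orthogonal parts are algebraic and freely generate a subgroup of $SO(3)$, and the open set condition holds, then for arbitrary ratios and translations every fibre of every $C^1$ map of rank $l$ into $\R^l$ meets $K$ in dimension at most $\max\{\dim_HK-l,0\}$.
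\end{abstract}

\section{Introduction}

\subsection{Overview}

The slices of a set $K\subseteq\R^d$ are its intersections with affine subspaces. By the slicing theorem of Marstrand \cite{Mar} and its higher dimensional version (see \cite{Mat}), a Borel set $K$ satisfies
\begin{equation}\label{eq:marstrand}
\dim_H(K\cap F)\le\max\{\dim_HK-(d-k),0\}
\end{equation}
for almost every translate $F$ of a given $k$-dimensional subspace. For a general set nothing can be said about a prescribed $F$. The conjectures of Furstenberg \cite{Fu} express the principle that, for sets of dynamical origin, (\ref{eq:marstrand}) should fail only for an algebraic reason. This paper is about that principle for self-similar sets.

The corresponding problem for images is better understood. Suppose that the orthogonal parts of the defining maps act on the Grassmannian with dense orbits. Then every $C^1$ image of full rank has the expected dimension. This was proved by Hochman and Shmerkin \cite{HS} under strong separation, and by Farkas \cite{Fa} with no separation condition. Recently Jin and Sahlsten \cite{JS} showed that if $d\ge3$ and the rotations are dense in $SO(d)$, then every projection of rank $l<\dim_HK$ has positive measure and almost all of its fibres have dimension $\dim_HK-l$. An upper bound for \emph{every} fibre is a different kind of statement. For instance, it bounds from below the dimension of the image of every subset of $K$.

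Such upper bounds were obtained by Shmerkin \cite{Sh} and Wu \cite{Wu} in their solutions of Furstenberg's intersection conjecture. They apply to planar self-similar sets whose maps share one irrational rotation, and \cite{Sh} also treats homotheties under an exponential separation condition. Corso and Shmerkin \cite{CS} extended the method of \cite{Sh} to homogeneous systems in $\R^d$ under further hypotheses. Very recently Shmerkin and Usuki \cite{SU} treated non-homogeneous planar sets whose angles satisfy a Diophantine condition, and noted that their method extends to commuting orthogonal parts.

In all of these works the rotations commute. When they do not, the convolution structure used in \cite{Sh,CS,SU} is lost. Moreover a slice selects the cylinders that it meets, and so it also selects the directions in which it is seen at smaller scales. Density of the rotations does not prevent large slices (Example \ref{ex:segment}).

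We treat arbitrary orthogonal parts. For every self-similar system we show that an exceptionally large slice forces a super-exponential concentration, which is an analogue for slices of Hochman's theorem \cite{Ho1,Ho2}. For algebraic systems we turn this into a formula for the largest slice. Our results do not contain those of \cite{Sh,CS,SU}, which include $L^q$-dimensions and particular directions.

Several ideas in the proof are borrowed. The passage from large slices to an ergodic measure is due to Furstenberg \cite{Fu}. We apply Hochman's inverse theorem after linearising over short ranges of scales, as in \cite{Ho2,BHR}, and Jordan and Rapaport \cite{JR} showed how to use such theorems for ergodic measures. Our Lemma \ref{lem:iso} plays the role that the zero entropy of the rotation factor has in the proofs of Wu \cite{Wu} and Austin \cite{Au}. The main new step is to study the slices of all dimensions together. At a suitable dimension $k$, comparison with dimension $k+1$ excludes the saturated subspaces of the inverse theorem, and comparison with dimension $k-1$ makes the slice non-degenerate. No assumption on the rotations is then needed.

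\subsection{Definitions and notation}

Let $\{S_i\}_{i\in\mathcal I}$ be a finite family of contracting similarities of $\R^d$, written $S_i(x)=r_iT_ix+a_i$ with $T_i$ orthogonal. We call it an \emph{SS-IFS}. Let $K$ be its attractor, let $s$ be its similarity dimension, defined by $\sum r_i^s=1$, and let $\cT$ be the group generated by the $T_i$. We write OSC for the open set condition, under which $\dim_HK=s$. The SS-IFS is \emph{algebraic} if the $r_i$ and the entries of the $T_i$ and $a_i$ are algebraic numbers.

For a word $u=u_1\dots u_n$ we write $S_u=S_{u_1}\circ\dots\circ S_{u_n}$, with ratio $r_u$ and orthogonal part $T_u$. A \emph{subsystem} is a family $\{S_u\}_{u\in\cU}$, where $\cU$ is a set of words of equal positive length. Logarithms are to base $2$. For $t\ge0$ let $\Lambda(t)$ be the set of words $u$ such that $r_u\le2^{-t}$ and no proper prefix of $u$ has this property. Fix a closed ball $B$, centred at $0$, that every $S_i$ maps into its interior.

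A \emph{$k$-flat} is an affine subspace of dimension $k$. We identify the flat $y+V$, where $y\perp V$, with the pair $(\pi_{V^\perp},y)$, where $\pi_{V^\perp}$ is the orthogonal projection. Distances between flats refer to this embedding in a Euclidean space. For $0\le k\le d$ put
\[
b_k=\limsup_{t\to\infty}\frac1t\log\max_F\#\{u\in\Lambda(t):S_u(B)\cap F\neq\emptyset\},
\]
where $F$ ranges over all $k$-flats. We shall see that
\begin{equation}\label{eq:chain}
b_d=s,\qquad0\le b_k\le b_{k+1}\le b_k+1 .
\end{equation}
Thus $b_k\ge\max\{s-(d-k),0\}$, and Marstrand's bound is the least value that $b_k$ can take. We call an index $0\le k<d$ \emph{critical} if $b_{k+1}<b_k+1$, and either $k=0$ or $b_{k-1}<b_k$.

\subsection{Statement of results}

The first proposition is of a standard kind. It explains why we study the numbers $b_k$.

\begin{prop}\label{prop:meaning}
Let $0\le k<d$.

(i) Let $g$ be a $C^1$ map from a neighbourhood of $K$ to $\R^{d-k}$ whose derivative has rank $d-k$ at each point of $K$. Then every set $K\cap g^{-1}(y)$ has upper box dimension at most $b_k$, and $\dim_Hg(A)\ge\dim_HA-b_k$ for every $A\subseteq K$.

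(ii) If the OSC holds then $b_0=0$ and $b_k=\max_F\dim_H(K\cap F)$, where $F$ ranges over all $k$-flats.
\end{prop}

There is an evident way for $b_k$ to be large. For a linear subspace $V$, let $\mathcal N(V,r)$ be the largest value of
\[
\#\{u:r_u=r,\ S_u(F')=F\}
\]
over all flats $F,F'$ parallel to $V$ with $F'\cap B\ne\emptyset$. These words preserve the direction $V$, and the maps that they induce on $\R^d/V$ agree exactly at a point. Let
\[
\sigma(V)=\limsup_{r\to0}\frac{\log\mathcal N(V,r)}{\log(1/r)},\qquad\sigma_j=\sup_{\dim V=j}\sigma(V).
\]
Then $\sigma_d=s$ and $\sigma_j\le b_j$. Our main result says that for algebraic systems there is no other source of large slices. We write $x^+=\max\{x,0\}$.

\begin{thm}\label{thm:formula}
For every algebraic SS-IFS in $\R^d$ and every $0\le k\le d$,
\begin{equation}\label{eq:formula}
b_k=\max_{0\le j\le d}\bigl(\sigma_j-(j-k)^+\bigr).
\end{equation}
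If $k$ is critical then $b_k=\sigma(V)$ for some $k$-dimensional subspace $V$ spanned by algebraic vectors.
\end{thm}

No separation condition is assumed, and $\cT$ is arbitrary. The term $j=d$ is Marstrand's bound.

The obstructions can often be described by self-similar subsets of $K$. Let $\kappa_j$ be the supremum of the similarity dimensions of the subsystems whose maps preserve a common $j$-flat. Let $\rho$ be the same supremum for the subsystems whose orthogonal parts have a common invariant subspace other than $\{0\}$ and $\R^d$. An empty supremum is taken to be $0$.

\begin{cor}\label{cor:sub}
Consider an algebraic SS-IFS.

(i) If the OSC holds then $b_k\le\max\{s-(d-k),\rho\}$ for $0\le k<d$.

(ii) If $d\le3$ and the OSC holds, or if $\cT$ is virtually abelian, then (\ref{eq:formula}) holds with $\kappa_j$ in place of $\sigma_j$.
\end{cor}

For example, in $\R^3$ under the OSC the largest Hausdorff dimensions of slices by planes and by lines are
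\[
\max\{s-1,\kappa_2,\kappa_1\}\qquad\text{and}\qquad\max\{s-2,\kappa_2-1,\kappa_1\}.
\]
When the rotations are far from commuting there is no obstruction, and the ratios and translations need not be algebraic.

\begin{thm}\label{thm:free}
Suppose that the $T_i$ have algebraic entries and freely generate a free group, in which no two non-commuting elements have a common invariant subspace other than $\{0\}$ and $\R^d$. Then $b_k=\max\{s-(d-k),b_0\}$ for all $k$. In particular, if the OSC holds then (\ref{eq:marstrand}) holds for every $k$-flat $F$.
\end{thm}

The condition on subspaces is automatic for a free subgroup of $SO(3)$, because the stabiliser of a line is virtually abelian. By Proposition \ref{prop:meaning}, under the hypotheses of Theorem \ref{thm:free} and the OSC, a $C^1$ map into $\R^l$ of rank $l\ge s$ preserves the Hausdorff dimension of every subset of $K$. The theorems of \cite{HS,Fa} give this for $K$ itself.

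Both theorems come from the following result, which has no arithmetic hypothesis.

\begin{thm}\label{thm:conc}
Let $k$ be a critical index of an arbitrary SS-IFS. Then there is a $k$-dimensional subspace $V$ with the following property. For all $C,\eps>0$ and all sufficiently large integers $n$, there are a flat $F$ parallel to $V$ and a set $\cU\subseteq\Lambda(n)$ of at least $2^{(b_k-\eps)n}$ words with the same ratio, such that the flats $S_u^{-1}(F)$, $u\in\cU$, all meet $K$ and lie within $2^{-Cn}$ of each other.
\end{thm}

By Lemma \ref{lem:critical} below, if $b_k>\max\{s-(d-k),0\}$ for some $k$ then Theorem \ref{thm:conc} applies to an index $j$ with $b_j\ge b_k$.

\section{Preliminaries}

Implied constants depend only on the SS-IFS unless we indicate otherwise. Error terms $o(t)$ in counting estimates are uniform over all flats.

\subsection{Cylinders near flats}

\begin{lem}\label{lem:tube}
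Fix $A\ge1$. For every $k$-flat $F$, the number of words $u$ with $r_u\ge2^{-t}$ and $\dist(S_u(0),F)\le Ar_u$ is at most $2^{b_kt+o(t)}$.
\end{lem}

\begin{proof}
Let $c=\min_i\log(1/r_i)$. Each such word lies in $\Lambda(t')$ for some multiple $t'\le t$ of $c$. For a given $t'$, the balls $S_u(B)$ have radius comparable to $2^{-t'}$, so each of them meets one of $O(A^d)$ fixed translates of $F$. Apply the definition of $b_k$ and sum over $t'$.
\end{proof}

The part of a $(k+1)$-flat that lies in $B$ is within $2^{-t}$ of the union of $O(2^t)$ $k$-flats. Hence $b_{k+1}\le b_k+1$. The rest of (\ref{eq:chain}) is clear. Lemma \ref{lem:tube} also gives $\sigma_j\le b_j$ and $\kappa_j\le b_j$. We have $\sigma_d=s$ because the words of $\Lambda(t)$ have only polynomially many ratios.

\begin{lem}\label{lem:thin}
Let $k\ge1$ and $0\le t_1\le t_2\le t$. Let $F$ be a $k$-flat, and assign a $(k-1)$-flat $G(u')$ to each $u'\in\Lambda(t_1)$. Consider the words $u\in\Lambda(t)$ such that $S_u(0)$ is within $O(2^{-t})$ of $F$ and within $O(2^{-t_2})$ of $G(u')$, where $u'$ is the prefix of $u$ in $\Lambda(t_1)$. Their number is at most
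\[
2^{b_kt-(b_k-b_{k-1})(t_2-t_1)+o(t)} .
\]
\end{lem}

\begin{proof}
Choose in turn $u'$, its extension $u''\in\Lambda(t_2)$, and $u$. Apply Lemma \ref{lem:tube} to the flats $F$, $S_{u'}^{-1}(G(u'))$ and $S_{u''}^{-1}(F)$ respectively.
\end{proof}

\begin{lem}\label{lem:critical}
For each $k$, the number $b_k$ is the maximum of $s-(d-k)$ and of the numbers $b_j-(j-k)^+$ with $j$ critical.
\end{lem}

\begin{proof}
By (\ref{eq:chain}) none of these numbers exceeds $b_k$. Let $j\ge k$ be maximal with $b_j=b_k+j-k$. If $j=d$ we are done. If $k<j<d$ then $j$ is critical. If $j=k<d$ then the least $j'$ with $b_{j'}=b_k$ is critical.
\end{proof}

\subsection{Entropy}

We write $H$ for Shannon entropy and $I$ for mutual information. The dyadic cube of side $2^{-j}$ that contains a point $x$ is denoted by $D_jx$. We often use that a random variable with $O(1)$ possible values, given the conditioning, changes entropies by $O(1)$.

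If $\xi$ is finite-valued and $\eta$ takes values in a compact metric space, then
\begin{equation}\label{eq:predict}
H(\xi\mid\eta)=\inf_g\E\bigl[-\log g(\xi\mid\eta)\bigr],
\end{equation}
where $g(\cdot\mid\eta)$ ranges over strictly positive probability vectors depending continuously on $\eta$. In particular, $H(\xi\mid\eta)$ is upper semi-continuous in the joint law.

For a probability measure $\mu$ on $\R^l$, let $H_q(\mu)=H(D_qx)/q$, where $x$ has law $\mu$. The \emph{component} $\mu^{x,i}$ is the normalised restriction of $\mu$ to $D_ix$, rescaled to $[0,1)^l$. Suppose that $\mu$ is supported in a fixed bounded set, that $x$ has law $\mu$, and that $i$ is uniform in $\{0,\dots,M-1\}$. Then the chain rule gives
\begin{equation}\label{eq:multi}
H_M(\mu)=\E H_q(\mu^{x,i})+O(q/M).
\end{equation}
For a subspace $E\subseteq\R^l$, we say that $\mu$ is \emph{$(E,\eps,q)$-saturated} if
\[
H_q(\mu)\ge H_q(\pi_{E^\perp}\mu)+\dim E-\eps .
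\]
We say that $\mu$ is \emph{$(E,\eps)$-concentrated} if the $\eps$-neighbourhood of some translate of $E$ has mass at least $1-\eps$. We use Hochman's inverse theorem \cite[Theorem 2.8]{Ho2}.

\begin{thm}\label{thm:inverse}
For all $R,\eps>0$ and $q\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $M$. Let $\mu,\nu$ be probability measures on $[-R,R]^l$ with $H_M(\mu*\nu)<H_M(\mu)+\delta$. Then there are subspaces $E_0,\dots,E_{M-1}$ such that, with probability at least $1-\eps$, the component $\mu^{x,i}$ is $(E_i,\eps,q)$-saturated and $\nu^{x',i}$ is $(E_i,\eps)$-concentrated. Here $i$ is uniform, $x$ has law $\mu$ and $x'$ has law $\nu$.
\end{thm}

\subsection{Heights}

Let $\KK$ be a real number field. Height means absolute logarithmic Weil height (see \cite{BG}). A non-zero element of $\KK$ of height $O(n)$ has modulus between $2^{-O(n)}$ and $2^{O(n)}$. A bounded number of field operations on numbers of height $O(n)$ gives a number of height $O(n)$. The entries of a product of $O(n)$ matrices from a fixed finite set over $\KK$ have height $O(n)$.

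\begin{lem}\label{lem:height}
Consider a homogeneous linear system in a bounded number of unknowns, with any number of equations, whose coefficients lie in $\KK$ and have height $O(n)$. Let $Z$ be its space of real solutions. Then the matrix of $\pi_Z$ has entries in $\KK$ of height $O(n)$. A vector that satisfies each equation up to an error $\eta$ lies within $2^{O(n)}\eta$ of $Z$.
\end{lem}

\begin{proof}
Let $Y$ be the matrix of a maximal independent set of equations. Then $x-\pi_Zx=Y^{\intercal}(YY^{\intercal})^{-1}Yx$.
\end{proof}

\section{A measure on the largest slices}\label{sec:measure}

Fix $0\le k<d$. For $\omega\in\mathcal I^{\mathbb N}$, let $\Pi\omega\in K$ be the point coded by $\omega$, and let $W(t)$ be the prefix of $\omega$ in $\Lambda(t)$. For an integer $n$, which will tend to infinity, we write $w=W(n)$. We write $v(j)$ for the prefix in $\Lambda(j)$ of the sequence that follows $w$ in $\omega$.

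Let $\PP$ be a probability measure on $\mathcal I^{\mathbb N}$, let $V$ be a $k$-dimensional subspace, and put $F=\Pi\omega+V$. We call $(\PP,V)$ \emph{extremal} if there is a number $\beta$ such that
\begin{align}
H(W(t))&=\beta t+o(t),\label{eq:A}\\
H(W(t)\mid F)&=b_kt+o(t),\label{eq:B}\\
H(v(Cn))&\le\beta Cn+o(n)\quad\text{for every }C\in\mathbb N.\label{eq:C}
\end{align}

To construct extremal pairs we use stationary processes $(\omega_j,V_j)_{j\in\mathbb Z}$, where $V_j$ is a $k$-dimensional subspace and $V_j=T_{\omega_j}^{-1}V_{j-1}$. For such a process write $\omega_i^j=\omega_i\dots\omega_j$ and $F_j=\Pi(\omega_{j+1}\omega_{j+2}\dots)+V_j$, so that $F_j=S_{\omega_j}^{-1}(F_{j-1})$. Let $\cP_j$ be the $\sigma$-algebra generated by $V_j$ and the letters $\omega_i$ with $i\le j$. Put
\[
\chi=\E\log(1/r_{\omega_1}),\qquad h=H(\omega_1\mid\omega_0,\omega_{-1},\dots),\qquad\varphi=\inf_q\frac1qH(\omega_1^q\mid F_0).
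\]
Given $\omega_1^j$, the flats $F_0$ and $F_j$ determine each other. By the chain rule and stationarity, the infimum is therefore a limit and
\begin{equation}\label{eq:phi}
\varphi=H(\omega_1\mid\cP_0,F_0).
\end{equation}

\begin{lem}\label{lem:var}
There is an ergodic process of this kind with $\varphi\ge b_k\chi$.
\end{lem}

\begin{proof}
These processes are the natural extensions of the invariant measures of the continuous map $\tau(\omega,V)=(\omega_2\omega_3\dots,T_{\omega_1}^{-1}V)$ on a compact space. The functional $\varphi$ is upper semi-continuous by (\ref{eq:predict}). It is affine, because mixing two measures changes the average of their conditional entropies by at most $1$. By Bauer's maximum principle, $\varphi-b_k\chi$ attains its maximum at an ergodic measure. So it suffices to find one invariant measure with $\varphi\ge b_k\chi$.

Along a sequence $t\to\infty$ there are a flat $F^t$, with direction $V^t$, and a set $\mathcal W$ of $2^{b_kt+o(t)}$ words $u\in\Lambda(t)$ such that $S_u(B)$ meets $F^t$. By the pigeonhole principle we may assume that these words have a common length $\ell$. Let $\omega$ be a uniformly random word of $\mathcal W$ followed by a fixed tail, and let $J$ be independent and uniform in $\{0,\dots,\ell-1\}$. After passing to a subsequence, the law of $\tau^J(\omega,V^t)$ converges to an invariant measure, and $t/\ell$ converges to its exponent $\chi$.

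The flat $F'=S_{\omega_1^J}^{-1}(F^t)$ meets $B$. Its distance from the flat attached to $\tau^J(\omega,V^t)$ is exponentially small in $\ell-J$. Moreover, for each fixed $q$,
\[
H(\omega_{J+1}^{J+q}\mid F')\ge\frac1\ell\sum_{j<\ell}H(\omega_{j+1}^{j+q}\mid\omega_1^j)=\frac q\ell\log\#\mathcal W+O(q^2/\ell).
\]
By upper semi-continuity the limit measure satisfies $H(\omega_1^q\mid F_0)\ge qb_k\chi$.
\end{proof}

The next lemma says that the direction carries no information about the next letter beyond that in the past letters.

\begin{lem}\label{lem:iso}
$H(\omega_1\mid\cP_0)=h$.
\end{lem}

\begin{proof}
Let $h'=H(\omega_1\mid\cP_0)\le h$ and let $\eps>0$. By (\ref{eq:predict}) there is a positive continuous $g(\omega_1\mid\omega_{1-q}^0,V_0)$, depending on finitely many letters, with $\E[-\log g]\le h'+\eps$. Choose $\eta>0$ such that moving the subspace by at most $\eta$ changes $\log g$ by at most $\eps$. Let $\widetilde V$ be a finite-valued function of $V_0$ that lies within $\eta$ of $V_0$.

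Orthogonal maps act isometrically on subspaces, so $T_{\omega_1^j}^{-1}\widetilde V$ is within $\eta$ of $V_j$ for \emph{all} $j$. Hence $H(\omega_{j+1}\mid\omega_1^j,\widetilde V)\le h'+2\eps$ for $j\ge q$. Summing over $j$ gives $h\le h'+2\eps$.
\end{proof}

\begin{prop}\label{prop:extremal}
Take the process given by Lemma \ref{lem:var}, and let $\PP$ be the conditional law of $\omega_1\omega_2\dots$ given $\cP_0$. Then almost surely $(\PP,V_0)$ is extremal, with $\beta=h/\chi$.
\end{prop}

\begin{proof}
Let $\iota$ be the conditional information function of $\omega_1$ given $\cP_0$. It lies in $L^2$, and its mean is $h$ by Lemma \ref{lem:iso}. The quantity $-\log\PP(W(t))$ is the Birkhoff sum of $\iota$ of length $|W(t)|$, and $|W(t)|/t\to1/\chi$ almost surely. Thus $-\frac1t\log\PP(W(t))\to h/\chi$ almost surely. The convergence is dominated by a multiple of the ergodic maximal function of $\iota$, which is integrable. Taking conditional expectations given $\cP_0$ proves (\ref{eq:A}).

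The same argument with the conditioning in (\ref{eq:phi}) shows that, almost surely,
\begin{equation}\label{eq:local}
-\frac1t\log\PP(W(t)\mid F_0)\to\varphi/\chi,
\end{equation}
and that $H(W(t)\mid F_0)=t\varphi/\chi+o(t)$ under $\PP$. Lemma \ref{lem:tube} gives $\varphi/\chi\le b_k$. Hence $\varphi/\chi=b_k$ and (\ref{eq:B}) holds.

For (\ref{eq:C}), choose a positive $g(\omega_1\mid\omega_{1-q}^0)$ with $\E[-\log g]\le h+\eps$. Let $Q$ be the Markov measure with these transition probabilities and uniform initial distribution. Up to $O(q)$, the quantity $-\log Q(v(Cn))$ is a difference of two Birkhoff sums of $-\log g$, each of length $O(n)$. So it is at most $(h+\eps)Cn/\chi+o(n)$ almost surely. The cylinders of $\Lambda(Cn)$ partition $\mathcal I^{\mathbb N}$, so $H(v(Cn))$ is at most the $\PP$-expectation of $-\log Q(v(Cn))$. Bounded convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:meaning}]
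(i) Fix a ball of radius $2^{-t}$ in $\R^{d-k}$, and call a word $u$ relevant if $g(S_u(K))$ meets this ball. Fix $q$. Suppose that $t'$ is large in terms of $g$ and $q$, that $t'+q\le t$, and that $u\in\Lambda(t')$. By differentiability, the points of $S_u(K)$ that are mapped into the ball lie within $O_g(2^{-t'-q})$ of a $k$-flat. By Lemma \ref{lem:tube}, $u$ has at most $2^{b_kq+o(q)}$ relevant extensions in $\Lambda(t'+q)$.

Iterating, and taking $q$ large, we find that the preimage in $K$ of any ball of radius $2^{-t}$ is covered by $2^{b_kt+o(t)}$ sets of diameter $O(2^{-t})$. This bounds the fibres. Lifting a cover of $g(A)$ to a cover of $A$ gives the second claim.

(ii) Under the OSC, a ball of radius $2^{-t}$ meets $O(1)$ of the sets $S_u(B)$ with $u\in\Lambda(t)$. Hence $b_0=0$. It also follows that $\Pi$ preserves the Hausdorff dimension of sets, when the cylinder of $u$ is given diameter $r_u$. By (\ref{eq:local}) and the mass distribution principle, $\Pi^{-1}(F_0)$ has dimension at least $b_k$ almost surely. The opposite inequality follows from (i).
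\end{proof}

\section{Independence along the slices}

This section contains the central estimate. It says that, given the slice, the first part of a word is almost independent of a much longer continuation.

\begin{prop}\label{prop:indep}
Suppose that $b_{k+1}<b_k+1$, and let $(\PP,V)$ be extremal. Then for every $C\in\mathbb N$,
\[
I\bigl(w;v(Cn)\mid F\bigr)=o(n).
\]
\end{prop}

\begin{proof}
Write $b=b_k$, $l=d-k$, $\alpha=\beta-b$, $N=Cn$ and $v=v(N)$. Identify $V^\perp$ with $\R^l$ and put $\pi=\pi_{V^\perp}$. Knowing $F$ is the same as knowing $\pi\Pi\omega$. Let $z$ be the point coded by the sequence that follows $w$, and set
\[
A(x)=2^n\pi S_w(x),\qquad y=A(z)=2^n\pi\Pi\omega .
\]

\medskip\noindent\emph{Step 1. Reduction.}
The word $W(j)$ determines $D_j(\pi\Pi\omega)$ up to $O(1)$ possibilities. By (\ref{eq:B}) and Lemma \ref{lem:tube}, we have $H(W(j)\mid D_j(\pi\Pi\omega))=bj+o(j)$. Hence $H(D_j(\pi\Pi\omega))=\alpha j+o(j)$, and so
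\begin{equation}\label{eq:y}
H(D_Ny\mid D_0y)=\alpha N+o(n).
\end{equation}
The word $wv(j)$ extends $W(n+j)$ by $O(1)$ letters. Thus (\ref{eq:A}) and (\ref{eq:B}) give, for $j=O(n)$,
\begin{equation}\label{eq:v}
H(v(j)\mid w)=\beta j+o(n),\qquad H(v\mid w,F)=bN+o(n).
\end{equation}
With (\ref{eq:C}) this shows that $I(w;v)=o(n)$. Since $v$ determines $D_Nz$ up to $O(1)$ possibilities,
\begin{equation}\label{eq:wz}
I(w;D_Nz)=o(n).
\end{equation}
We shall prove that
\begin{equation}\label{eq:goal}
H(D_Ny\mid D_0y,v)=o(n).
\end{equation}
This suffices, because by (\ref{eq:C}) and (\ref{eq:y}) it gives
\begin{align*}
H(v\mid F)\le H(v\mid D_Ny)&=H(v\mid D_0y)+H(D_Ny\mid D_0y,v)-H(D_Ny\mid D_0y)\\
&\le\beta N-\alpha N+o(n)=bN+o(n),
\end{align*}
and we can then subtract the second identity in (\ref{eq:v}).

\medskip\noindent\emph{Step 2. Convolutions in short ranges of scales.}
We fix a small $\eps>0$, then a large $q$, then a large $M$, and finally let $n\to\infty$. Terms $o(1)$ refer to the last limit. We may assume that $M$ divides $N$, since changing $N$ by less than $M$ changes the entropies above by $O(M)$. The index $t$ runs over $\{0,M,\dots,N-M\}$, and $\av$ denotes the average over $t$.

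The linear part of $A$ is an orthogonal projection of rank $l$, followed by an isometry onto $\R^l$ and a multiplication by a number in $[\min_ir_i,1]$. Let $L=L(w)$ be a map of the same kind that lies within $2^{-M}$ of it, chosen from a finite set that depends only on $M$. Let $z_t$ be the lower corner of $D_tz$, and put
\[
\cG_t=\bigl(L,\,z_t,\,D_tA(z_t)\bigr),\qquad X_t=2^tL(z-z_t),\qquad Y_t=2^tA(z_t)\bmod\mathbb Z^l\in[0,1)^l .
\]
Both $\cG_t$ and $Y_t$ are functions of $(w,z_t)$. Up to an integer vector determined by $\cG_t$,
\begin{equation}\label{eq:lin}
2^ty=X_t+Y_t+O(2^{-M}).
\end{equation}
Let $\mu_t$ and $\nu_t$ be the conditional laws of $X_t$ and $Y_t$ given $\cG_t$.

Given $D_ty$, $L$ and $D_Nz$, there are $O(1)$ possibilities for $\cG_t$. If we also know $D_MY_t$, then by (\ref{eq:lin}) there are $O(1)$ possibilities for $D_{t+M}y$. Summing over $t$, and using that $L$ has boundedly many values, we get
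\begin{equation}\label{eq:upper}
\frac1NH(D_Ny\mid D_0y,v)\le\av\E H_M(\nu_t)+O(1/M)+o(1).
\end{equation}

Next we show that $X_t$ and $Y_t$ are almost independent at the relevant precision. Since $\cG_t$ consists of $z_t$ and a function of $(w,z_t)$,
\[
I(D_{t+M}z;D_MY_t\mid\cG_t)\le I(D_{t+M}z;w\mid\cG_t)\le I(D_{t+M}z;w\mid D_tz).
\]
By (\ref{eq:wz}) and the chain rule, the average of the right hand side is $o(1)$. By Pinsker's inequality, the conditional law of the pair $(D_{t+M}z,D_MY_t)$ is on average $o(1)$-close in total variation to the product of its marginals.

Given $\cG_t$, this pair has a number of values bounded in terms of $M$, and it determines $X_t+Y_t$ up to $O(2^{-M})$. Entropy is uniformly continuous on a finite simplex. Hence, by (\ref{eq:lin}),
\[
M\av\E H_M(\mu_t*\nu_t)=\av H(D_{t+M}y\mid\cG_t)+O(1)+o(1).
\]
Now $\cG_t$ determines $D_ty$ up to $O(1)$ possibilities, so (\ref{eq:y}) gives
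\begin{equation}\label{eq:conv}
\av\E H_M(\mu_t*\nu_t)\le\alpha+O(1/M)+o(1).
\end{equation}

\medskip\noindent\emph{Step 3. Projections of the components.}
Let $0\le i<M$ and $p\in\mathbb N$, and let $E\subseteq\R^l$ be any subspace determined by $\cG_t$. We claim that
\begin{multline}\label{eq:proj}
H\bigl(D_{i+p}\,\pi_{E^\perp}X_t\mid\cG_t,D_iX_t\bigr)\\
\ge H\bigl(v(t+i+p)\mid w,v(t+i)\bigr)-p\,\E b_{k+\dim E}-o(p),
\end{multline}
where the term $o(p)$ depends only on $p$ and the SS-IFS.

To see this, condition further on $w$ and $v(t+i)$. This can only decrease the left hand side. It confines $z$ to a set of diameter $O(2^{-t-i})$, so it leaves $O(1)$ possibilities for $(\cG_t,D_iX_t)$. Therefore the conditional entropy of $v(t+i+p)$, given all these variables, is at least the first term on the right of (\ref{eq:proj}) minus $O(1)$.

If we also reveal $D_{i+p}\,\pi_{E^\perp}X_t$, then $z$ is within $O(2^{-t-i-p})$ of a known flat parallel to $L^{-1}(E)$. This flat has dimension $k+\dim E$. Apply Lemma \ref{lem:tube} to its preimage under $S_{v(t+i)}$. It shows that at most $2^{pb_{k+\dim E}+o(p)}$ possibilities remain for $v(t+i+p)$. The left hand side of (\ref{eq:proj}) is at least the resulting drop in entropy, which proves the claim.

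Take $E=\{0\}$, $i=0$ and $p=M$. The first terms on the right of (\ref{eq:proj}) telescope, and (\ref{eq:v}) gives
\begin{equation}\label{eq:lower}
\av\E H_M(\mu_t)\ge\alpha-\eps_M-o(1),
\end{equation}
where $\eps_M\to0$ as $M\to\infty$.

\medskip\noindent\emph{Step 4. The inverse theorem.}
Let $\delta$ be given by Theorem \ref{thm:inverse} for $\eps$, $q$ and $R=\sqrt d$. We always have $H_M(\mu_t*\nu_t)\ge H_M(\mu_t)-O(1/M)$. By (\ref{eq:conv}), (\ref{eq:lower}) and Markov's inequality, if $M$ and then $n$ are large, we have
\[
H_M(\mu_t*\nu_t)<H_M(\mu_t)+\delta
\]
with probability at least $1-\eps$ over $t$ and $\cG_t$. In that case let $E_0,\dots,E_{M-1}$ be the subspaces given by Theorem \ref{thm:inverse}. Otherwise let them all be $\{0\}$. Let $\zeta$ be the probability that $E_i\ne\{0\}$, where $t$ and $i$ are uniform.

Apply (\ref{eq:proj}) with $p=q$ and $E=E_i$, and average over $t$ and $i$. By (\ref{eq:v}) and telescoping, the average of $H(v(t+i+q)\mid w,v(t+i))$ is $\beta q+o(1)$. So (\ref{eq:multi}) and saturation give, when $q$, $M$ and $n$ are large,
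\[
\av\E H_M(\mu_t)\ge\beta+\av\E\bigl[\dim E_i-b_{k+\dim E_i}\bigr]-O(\eps).
\]
Put $\gamma=b+1-b_{k+1}$, which is positive by assumption. By (\ref{eq:chain}) we have $j-b_{k+j}\ge\gamma-b$ for every $j\ge1$. Hence the right hand side is at least $\alpha+\gamma\zeta-O(\eps)$. By (\ref{eq:conv}) the left hand side is at most $\alpha+O(\eps)$. Thus $\zeta=O(\eps)$.

It follows that, with probability $1-O(\eps)$, a component of $\nu_t$ is $(\{0\},\eps)$-concentrated. Let $q'=\lfloor\log(1/\eps)\rfloor$. Such a component has $H_{q'}=O(1/q')$, so (\ref{eq:multi}) gives $\av\E H_M(\nu_t)=O(1/q')$. Since $\eps$ is arbitrary, (\ref{eq:upper}) proves (\ref{eq:goal}).
\end{proof}

\section{Proof of Theorem \ref{thm:conc}}

Theorem \ref{thm:conc} follows at once from Proposition \ref{prop:extremal} and the next statement.

\begin{prop}\label{prop:class}
Let $k$ be critical, let $(\PP,V)$ be extremal, and let $C\in\mathbb N$. Let $\cU_n(\omega)$ be the set of words $u\in\Lambda(n)$ such that $r_u=r_w$, and $S_u^{-1}(F)$ meets $K$ and lies within $2^{-Cn}$ of $S_w^{-1}(F)$. Then for every $\eps>0$,
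\[
\PP\bigl(\#\cU_n(\omega)\ge2^{(b_k-\eps)n}\bigr)\to1 .
\]
\end{prop}

\begin{proof}
Write $b=b_k$, $N=4Cn$, $v=v(N)$ and $F'=S_w^{-1}(F)$. The flat $F'$ is a function of $(w,F)$, and it meets $S_v(K)$. Let $v_0,\dots,v_k$ be copies of $v$ that are conditionally independent given $(w,F)$. By Proposition \ref{prop:indep},
\begin{equation}\label{eq:copies}
I(w;v_0,\dots,v_k\mid F)\le(k+1)I(w;v\mid F)=o(n).
\end{equation}
The points $x_j=S_{v_j}(0)$ lie within $O(2^{-N})$ of $F'$. We claim that, with probability $1-o(1)$, they determine $F'$ up to an error $O(2^{-N/2})$. This is clear if $k=0$.

Let $k\ge1$. Let $p(w,F)$ be the maximum, over all $(k-1)$-flats, of the conditional probability that $S_v(0)$ lies within $2^{-N/(2k)}$ of the flat. Given $(w,F)$ there are at most $2^{bN+o(N)}$ possible words $v$. By Lemma \ref{lem:thin}, at most $2^{(b-c)N+o(N)}$ of them are this close to a given $(k-1)$-flat, where $c=(b-b_{k-1})/(2k)>0$. Hence
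\[
H(v\mid w,F)\le bN-cN\,\E p+o(N),
\]
and (\ref{eq:v}) shows that $\E p\to0$.

So with probability $1-o(1)$ each $x_j$ is at distance more than $2^{-N/(2k)}$ from the affine hull of the previous ones. The simplex that they span then has $k$-dimensional volume at least a constant times $2^{-N/2}$. Any $k$-flat passing within $O(2^{-N})$ of its vertices is within $O(2^{-N/2})$ of their affine hull. This proves the claim.

The cube $D_{N/2}F'$ has $2^{O(N)}$ possible values, so the claim gives $H(D_{N/2}F'\mid v_0,\dots,v_k)=o(n)$. With (\ref{eq:copies}) we obtain
\[
H(D_{N/2}F'\mid F)=o(n).
\]
The ratio $r_w$ has polynomially many values. So by (\ref{eq:B}),
\[
\E\log\#\cU_n\ge H(w\mid F,r_w,D_{N/2}F')=bn+o(n).
\]
By Lemma \ref{lem:tube} we always have $\log\#\cU_n\le bn+o(n)$. Markov's inequality completes the proof.
\end{proof}

\section{Systems with algebraic parameters}

To prove Theorem \ref{thm:formula} we first show that the subspace $V$ in Theorem \ref{thm:conc} is algebraic. This makes it recurrent. We then replace the approximate coincidences by exact ones.

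The next lemma says that a large slice cannot follow a quadric.

\begin{lem}\label{lem:quadric}
Let $k\ge1$ and let $F$ be a $k$-flat that meets $B$. Let $f$ be a polynomial of degree at most $2$ on $F$ with $\sup_{F\cap2B}|f|=1$. Let $\cU\subseteq\Lambda(n)$, and suppose that for each $u\in\cU$ there is $x_u\in F\cap2B$ with $|x_u-S_u(0)|=O(2^{-n})$ and $|f(x_u)|\le2^{-n}$. Then
\[
\#\cU\le2^{b_kn-(b_k-b_{k-1})n/4+o(n)} .
\]
\end{lem}

\begin{proof}
We may assume that $n$ is large and $\cU\ne\emptyset$. Then the supremum of $|\nabla f|$ on $F\cap2B$ is bounded below by a positive constant.

First consider the words with $|\nabla f(x_u)|\le2^{-n/4}$. If there are any, then some coordinate of the affine map $\nabla f$ has slope bounded below. So all these points $x_u$ lie within $O(2^{-n/4})$ of one $(k-1)$-flat. Apply Lemma \ref{lem:thin} with $t_1=0$ and $t_2=n/4$.

Now let $u$ and $u'$ be two of the remaining words with the same prefix in $\Lambda(n/2)$. By Taylor's formula, $|\nabla f(x_u)\cdot(x_{u'}-x_u)|=O(2^{-n})$. So for each prefix these points lie within $O(2^{-3n/4})$ of one $(k-1)$-flat. Apply Lemma \ref{lem:thin} with $t_1=n/2$ and $t_2=3n/4$.
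\end{proof}

\begin{lem}\label{lem:algV}
Suppose that the parameters of the SS-IFS lie in a real number field $\KK$. Let $k$ be critical, and let $V$ have the property stated in Theorem \ref{thm:conc}. Then $V$ is defined over $\KK$.
\end{lem}

\begin{proof}
We may assume that $k\ge1$. Fix $\eps<(b_k-b_{k-1})/4$ and a large $C$, and take $F$ and $\cU$ as in Theorem \ref{thm:conc}. Let $r$ be the common ratio. No implied constant below depends on $C$.

In the space of polynomials of degree at most $2$ on $\R^d$, normed by their coefficients, consider the subspace
\[
Z=\{f:f\circ S_u=f\circ S_{u'}\text{ for all }u,u'\in\cU\}.
\]
Lemma \ref{lem:height} applies to its defining equations. Since $|\nabla(f\circ S_u)|^2=r^2|\nabla f|^2\circ S_u$, the space $Z$ is closed under $f\mapsto|\nabla f|^2$. Put
\[
Z_0=\{e\in\R^d:\partial_ef=0\text{ for all }f\in Z\}.
\]
The columns of $\pi_Z$ span $Z$, so Lemma \ref{lem:height} applies to $Z_0$ as well. We show that $Z_0$ is very close to $V$.

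Let $f_F=\dist(\cdot,F)^2$. Then $f_F\circ S_u=r^2f_{S_u^{-1}(F)}$, so $f_F$ satisfies the equations of $Z$ up to $O(2^{-Cn})$. Hence it lies within $2^{-Cn+O(n)}$ of $Z$. The gradient of $\partial_ef_F$ is $2\pi_{V^\perp}e$. It follows that every unit vector of $Z_0$ is within $2^{-Cn+O(n)}$ of $V$.

Conversely, let $f\in Z$ have norm $O(1)$. Choose a point $x\in K$ on one of the flats $S_u^{-1}(F)$. For all $u\in\cU$ the point $S_u(x)$ is within $O(2^{-Cn})$ of a point $x_u\in F$, and $f(S_u(x))$ has the same value $c$. Thus $|f(x_u)-c|=O(2^{-Cn})$. Apply Lemma \ref{lem:quadric} to the normalised restriction of $f-c$ to $F$. By our choice of $\eps$, it shows that
\[
\sup_{F\cap2B}|f-c|\le2^{-(C-2)n}
\]
for large $n$. So for every unit vector $e\in V$, both $\partial_ef$ and $\partial_e^2f$ are $O(2^{-(C-2)n})$ on $F\cap B$.

The same conclusion holds for $|\nabla f|^2\in Z$, and $\partial_e^2|\nabla f|^2=2|\nabla\partial_ef|^2$. Hence the affine function $\partial_ef$ has a small value at one point and a small gradient, and its norm is $O(2^{-(C-2)n/2})$. By Lemma \ref{lem:height}, $e$ lies within $2^{-Cn/2+O(n)}$ of $Z_0$.

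We have shown that for every large $n$ there is a matrix over $\KK$, with entries of height $O(n)$, that lies within $2^{-Cn/2+O(n)}$ of $\pi_V$. If $C$ is large enough then the matrices for $n$ and $n+1$ must be equal. So they are eventually constant, and equal to $\pi_V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
By (\ref{eq:chain}) the right hand side of (\ref{eq:formula}) is at most $b_k$. By Lemma \ref{lem:critical} it suffices to prove the last assertion of the theorem.

Let $k$ be critical, and take the process of Section \ref{sec:measure}. By Propositions \ref{prop:extremal} and \ref{prop:class} and Lemma \ref{lem:algV}, the subspace $V_0$ is almost surely defined over $\KK$. Its law is therefore purely atomic. By the ergodic theorem, almost surely the set of $j$ with $V_j=V_0$ has a positive density. Fix a past for which $(\PP,V)$ is extremal, where $V=V_0$, and for which this holds $\PP$-almost surely.

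Fix $\eps\in(0,1)$ and a large $C$. For large $n$ there is a sequence $\omega$ with two properties. First, $\#\cU_n(\omega)\ge2^{(b_k-\eps)n}$. Second, $\omega$ begins with $wu_0$, where $|u_0|\le\eps n$ and $T_{wu_0}V=V$.

For $u\in\cU_n(\omega)$, the projections onto $T_u^{-1}V$ and $T_w^{-1}V$ have entries of height $O(n)$ and differ by at most $2^{-Cn}$. So they are equal, and $T_{uu_0}V=V$. Write $F=y+V$ with $y\perp V$. The point $y$ satisfies the equations
\[
\pi_{V^\perp}\bigl(S_{uu_0}^{-1}(y)-S_{wu_0}^{-1}(y)\bigr)=0,\qquad u\in\cU_n(\omega),
\]
up to an error $2^{-Cn+O(n)}$. Apply Lemma \ref{lem:height} to the vector $(y,1)$ and the homogenised system. It gives an exact solution $y'$ within $2^{-Cn+O(n)}$ of $y$.

The flat $F'=S_{wu_0}^{-1}(y'+V)$ is parallel to $V$. It is within $2^{-Cn+O(n)}$ of $S_{wu_0}^{-1}(F)$, which meets $K$, so it meets $B$. All the maps $S_{uu_0}$ send $F'$ onto $y'+V$, and they have a common ratio, which is at least $2^{-n-O(\eps n)}$. Hence $\sigma(V)\ge b_k-O(\eps)$. Since $V$ does not depend on $\eps$, we get $\sigma(V)=b_k$.
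\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
We use Lemma \ref{lem:critical}. Let $j$ be critical, and let $V$ be given by Theorem \ref{thm:formula}. For arbitrarily small $r$ there are $r^{-b_j+o(1)}$ words $u$ of ratio $r$ that preserve $V$ and whose induced maps on $\R^d/V$ agree at a point. After discarding all but a logarithmic proportion of them, we may assume that they have equal length. They then form a subsystem of similarity dimension $b_j-o(1)$. So $b_j\le\rho$ if $j\ge1$. Since $b_0=0$ under the OSC, this proves (i).

For (ii) it suffices to show that $b_j\le\kappa_j$. Suppose that the $T_u$ induce only polynomially many maps on $\R^d/V$, as a function of the length. Then we may pass to a subfamily on which this map is constant. The induced similarities now have the same linear part and agree at a point, so they are equal. Their fixed point is a $j$-flat preserved by the whole subfamily, and hence $b_j\le\kappa_j$.

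The supposition holds if $\cT$ is virtually abelian, because $\cT$ then has polynomial growth. It is trivial if $d-j=1$. Under the OSC the case $j=0$ needs no proof, so only $d=3$, $j=1$ remains.

In that case we may assume that the $T_u$ all have the same determinant on $V^\perp$. Fix one word $u_0$. Each $T_uT_{u_0}^{-1}$ acts on the plane $V^\perp$ as multiplication by one of its complex eigenvalues. This eigenvalue lies in a number field that depends only on $V$ and $\KK$. It is a unit outside a fixed finite set of places, and its height is $O(|u|)$. By Dirichlet's $S$-unit theorem there are only polynomially many such numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
By Lemma \ref{lem:critical} it suffices to show that no index $0<j<d$ is critical. Suppose that one is. Then $b_j>b_{j-1}\ge0$, so Theorem \ref{thm:conc} gives a set $\cU$ of exponentially many words for which the subspaces $T_u^{-1}V$ are within $2^{-Cn}$ of each other.

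Fix $u_0\in\cU$. The matrix $\pi_V$ commutes with each $T_uT_{u_0}^{-1}$ up to an error $O(2^{-Cn})$. If $C$ is large then, by Lemma \ref{lem:height}, some symmetric matrix within $1/4$ of $\pi_V$ commutes exactly with all of them. Its spectral subspace for the eigenvalues above $1/2$ has dimension $j$ and is invariant under every $T_uT_{u_0}^{-1}$.

By hypothesis these elements commute with each other, so they lie in a cyclic subgroup of the free group $\cT$. They are distinct and have word length $O(n)$. A cyclic subgroup of a free group has only $O(n)$ such elements, which is a contradiction.
\end{proof}

\section{Examples and questions}

We give one example in which every slice obeys Marstrand's bound and one in which this fails, and then state two problems.

\begin{example}\label{ex:free}
Let $R_1$ and $R_2$ be the rotations of $\R^3$ by the angle $\arccos(3/5)$ about two coordinate axes. They are rational matrices that freely generate a free group \cite{Sw}. So do the matrices $T_i=R_1^iR_2R_1^{-i}$, $1\le i\le m$. Choose any ratios and translations such that the images of the unit ball are disjoint subsets of it. By varying $m$ and the ratios we can obtain any dimension $s\in(0,3)$.

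By Theorem \ref{thm:free} and Proposition \ref{prop:meaning}, every plane meets $K$ in upper box dimension at most $\max\{s-1,0\}$, and every line meets it in upper box dimension at most $\max\{s-2,0\}$. Both values are attained as Hausdorff dimensions.
\end{example}

\begin{example}\label{ex:segment}
Take the maps $x\mapsto x/2$ and $x\mapsto(x+e_1)/2$ of $\R^3$. Add two maps with a very small ratio and with orthogonal parts $R_1$ and $R_2$, placed so that the OSC holds for the open unit cube. Then $\cT$ is dense in $SO(3)$ and $s$ is close to $1$, but $K$ contains a line segment. So density of $\cT$, which suffices for the projection theorems of \cite{HS,Fa}, does not imply (\ref{eq:marstrand}) for all slices. Here the obstruction is $\kappa_1\ge1$.
\end{example}

In the proof of Corollary \ref{cor:sub} we used that the rotations induced on $\R^d/V$ are few. We have not been able to avoid this in general.

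\begin{question}
Does (\ref{eq:formula}) hold with $\kappa_j$ in place of $\sigma_j$ for every algebraic SS-IFS?
\end{question}

The exact overlaps conjecture on the line was recently proved with no arithmetic assumption \cite{OA,KK}. This suggests the following question.

\begin{question}
Does (\ref{eq:formula}) hold for every SS-IFS?
\end{question}

\end{document}
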